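\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\title{Artin groups with large labels virtually embed into right-angled Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Coxeter groups, and more generally rotation groups, virtually embed into their right-angled counterparts. We show that the same phenomenon occurs for Artin groups as soon as all the finite labels are at least six, whatever the defining graph is. As a consequence, these Artin groups are linear over $\mathbb{Z}$, virtually residually torsion-free nilpotent, and a-T-menable.
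\end{abstract}

\tableofcontents

\section{Introduction}

\noindent
Several families of groups defined from labelled graphs contain a \emph{right-angled} subfamily, in which only commutations are allowed and which is much better understood than the rest. One may hope to reduce the general case to the right-angled one by passing to a finite-index subgroup. For Coxeter groups, this was achieved by Haglund and Wise \cite{HWCox}. Genevois \cite{Rotation} extended their theorem to the \emph{rotation groups}, or \emph{periagroups}, of \cite{Mediangle}. The generators of a periagroup may have arbitrary orders, but two generators satisfying a braid relation of length $\geq 3$ must be involutions. This article deals with braid relations between generators of infinite order, that is, with Artin groups.

\begin{definition}
Let $\Gamma$ be a simplicial graph, each of whose edges $\{s,t\}$ carries a label $m_{st} \in \mathbb{N}_{\geq 2}$. The \emph{Artin group} $A(\Gamma)$ is
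$$\Big\langle\, s \in V(\Gamma) \ \Big|\ \underbrace{sts \cdots}_{m_{st} \text{ letters}} = \underbrace{tst \cdots}_{m_{st} \text{ letters}} \ \text{ for every edge } \{s,t\} \,\Big\rangle.$$
It is \emph{right-angled} when all the labels are $2$. For an unlabelled graph $\Lambda$, the notation $A(\Lambda)$ always refers to the right-angled Artin group.
\end{definition}

\noindent
The problem of deciding which Artin groups virtually embed into right-angled Artin groups goes back to Haglund and Wise; see \cite{HWCox, WiseICM}. Such an embedding is known when $\Gamma$ is a tree, because the group then comes from a graph manifold with boundary \cite{Brunner, PW}, and proper actions on CAT(0) cube complexes have been constructed for some triangle-free graphs \cite{HaettelTriangle}. Triangles are a serious difficulty. A two-dimensional Artin group whose graph contains a triangle is never virtually cocompactly cubulated \cite{HJP, HaettelCubulated}, so the usual route to virtual specialness is closed. Linearity is known for Artin groups of spherical type \cite{Bigelow, Krammer, CohenWales, Digne} but is open in general, and already the residual finiteness of many three-generator Artin groups is a substantial theorem \cite{Jankiewicz}. Our main result makes no assumption on the underlying graph.

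\begin{thm}\label{thm:Main}
Let $\Gamma$ be a finite labelled graph all of whose labels are $\geq 6$. Then $A(\Gamma)$ contains a finite-index subgroup that embeds into a finitely generated right-angled Artin group.
\end{thm}

\noindent
Thus, these Artin groups inherit many properties from the right-angled ones. To our knowledge, the conclusions below are new for the class as a whole, and in particular for complete graphs.

\begin{cor}\label{cor:Main}
Let $\Gamma$ be a finite labelled graph all of whose labels are $\geq 6$.
\begin{itemize}
	\item $A(\Gamma)$ embeds into $\mathrm{GL}_n(\mathbb{Z})$ for some $n$ \cite{HsuWise}. Hence it is residually finite, and it embeds into a finitely presented simple group \cite{Scott}.
	\item $A(\Gamma)$ is virtually residually torsion-free nilpotent \cite{DK}, hence virtually bi-orderable, and it is virtually RFRS \cite{AgolFibering}.
	\item $A(\Gamma)$ acts properly on a locally finite, finite-dimensional CAT(0) cube complex. Hence it is a-T-menable and weakly amenable \cite{NR, GH}.
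\end{itemize}
\end{cor}

\noindent
The bound $6$ is the one our argument needs. We do not claim that it is optimal, and we prove nothing about smaller labels.

\medskip \noindent
The proof of Theorem~\ref{thm:Main} does not cubulate $A(\Gamma)$ directly. We first embed $A(\Gamma)$ into a group $G$, a finite extension of a more symmetric Artin group, in which every edge of the defining graph is flipped by an involution. In $G$, each braid relation says that a certain element $z_q$ is central in a two-generator subgroup. Killing these elements, and not merely large powers of them, yields a cubulated hyperbolic group $H$, to which Agol's theorem applies. (See Section~\ref{section:Quotient}.) It remains to recover the kernel $K$ of $G \to H$. For this, we construct a graph $\Lambda$ of \emph{walls}, on which $H$ acts, and a morphism
$$\psi : G \to A(\Lambda) \rtimes H.$$
(See Section~\ref{section:Walls}.) The target virtually embeds into a right-angled Artin group, by the criterion of Section~\ref{section:Wreath}. The heart of the matter is that $\psi$ is injective on $K$. We find a generating set of $K$ indexed by convex pieces of the complex of $H$, called \emph{blocks}, and we show that its image freely generates a free group. The geometric input is that every block has two walls that are seen by no other block at most as far from a basepoint. (See Section~\ref{section:Free} for the algebraic criterion and Section~\ref{section:Proof} for the conclusion.)

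\medskip \noindent
Several ingredients have antecedents. The morphism $\psi$ is an analogue of the Haglund--Wise embedding and of the representation used by Crisp and Paris to solve the Tits conjecture \cite{CP}. The criterion of Section~\ref{section:Wreath} is a variation on the criteria of \cite{HWCox, SpecialBis}. Our generating set of $K$ is in the spirit of the Cohen--Lyndon theorem \cite{CL}, and the symmetrisation of $\Gamma$ is an elementary instance of the extension property for partial automorphisms \cite{Hrushovski}.

\section{Preliminaries}

\subsection{Median graphs}

\noindent
Median graphs are the one-skeletons of CAT(0) cube complexes \cite{Chepoi}. We use the following standard facts about a median graph $Y$; see \cite{Chepoi, Sageev, HWSpecial}.
\begin{description}
	\item[(M1)] A connected subgraph is convex as soon as it contains every square of which it contains two consecutive edges.
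	\item[(M2)] If $C$ is a non-empty convex subgraph and $o$ a vertex, there is a unique $u \in C$, the \emph{gate} of $o$, such that $d(o,y)=d(o,u)+d(u,y)$ for all $y \in C$. Consequently, $u$ is the only vertex of $C$ that has no neighbour in $C$ closer to $o$.
	\item[(M3)] Three pairwise intersecting convex subgraphs have a common vertex.
	\item[(M4)] $Y$ is bipartite. If two neighbours of a vertex $y$ are both closer to $o$ than $y$, they span with $y$ a square whose fourth vertex is at distance $d(o,y)-2$ from $o$.
	\item[(M5)] Carriers of hyperplanes are convex. Two distinct edges with a common endpoint lie in distinct hyperplanes, and they span a square if these hyperplanes are transverse. An edge that has an endpoint in a convex subgraph $C$, and whose hyperplane crosses $C$, lies in $C$.
\end{description}
Recall that a subset of a group is \emph{separable} if it is closed in the profinite topology.

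\begin{thm}[\cite{Agol, HWSpecial, Minasyan}]\label{thm:Separable}
Let $H$ be a hyperbolic group acting properly and cocompactly on a median graph. For all quasiconvex subgroups $A,B \leq H$ and every $h \in H$, the double coset $AhB$ is separable in $H$.
\end{thm}

\noindent
Indeed, $H$ is virtually special by \cite{Agol}, so its quasiconvex subgroups are separable by \cite{HWSpecial}, and then so are their products by \cite{Minasyan}.

\subsection{Partial commutations}\label{section:Traces}

\noindent
Let $\Lambda$ be a simplicial graph, possibly infinite. A non-empty word that represents $1$ in $A(\Lambda)$ contains a subword $\ell^{\epsilon} w \ell^{-\epsilon}$, where $\epsilon = \pm 1$ and every letter of $w$ is adjacent to $\ell$ \cite{Servatius}.

\medskip \noindent
We denote by $M(\Lambda)$ the monoid generated by $V(\Lambda)$ subject to the commutation of adjacent vertices. It is cancellative. Moreover, if $y_1 \cdots y_n = x_1 \cdots x_n$ in $M(\Lambda)$, where the $x_i$ and $y_i$ are vertices, then there is some $j$ such that $y_1=x_j$ and such that $x_j$ is adjacent to each of $x_1, \ldots, x_{j-1}$. (Follow the first letter along a sequence of commutations.)

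\section{Semidirect products over hyperbolic groups}\label{section:Wreath}

\noindent
In this section, we show that the group in which we will embed our Artin group has the desired property.

\begin{prop}\label{prop:Wreath}
Let $H$ be a hyperbolic group acting properly and cocompactly on a locally finite median graph $Y$, and acting by automorphisms on a simplicial graph $\Lambda$. Assume that there is an equivariant family $(C_\ell)_{\ell \in V(\Lambda)}$ of non-empty convex subgraphs of $Y$ such that:
\begin{itemize}
	\item each vertex of $Y$ belongs to $C_\ell$ for only finitely many $\ell$;
	\item $C_\ell \cap C_{\ell'} \neq \emptyset$ whenever $\ell$ and $\ell'$ are adjacent.
\end{itemize}
Then $A(\Lambda) \rtimes H$ virtually embeds into a finitely generated right-angled Artin group.
\end{prop}

\begin{proof}
An \emph{object} is either a hyperplane of $Y$ or a vertex of $\Lambda$. The \emph{support} of a hyperplane is its carrier, and the support of $\ell \in V(\Lambda)$ is $C_\ell$. Let $\Omega$ be the graph on the set of objects in which two hyperplanes are adjacent if they are transverse, a hyperplane is adjacent to $\ell$ if it crosses $C_\ell$, and two vertices of $\Lambda$ are adjacent if they are so in $\Lambda$. Adjacent objects have intersecting supports. Fix a vertex $o \in Y$.

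\begin{claim}\label{claim:Subgroup}
There exists a finite-index normal subgroup $N \lhd H$ such that:
\begin{itemize}
	\item[(i)] for all objects $a,b$ with intersecting supports and every $n \in N$, if $nb=a$ then $b=a$, and if $nb$ is adjacent to $a$ then $b$ is adjacent to $a$;
	\item[(ii)] no element of $N$ swaps the two halfspaces of a hyperplane;
	\item[(iii)] no non-trivial element of $N$ fixes $o$.
\end{itemize}
\end{claim}

\noindent
Each vertex of $Y$ lies in the supports of finitely many objects, and $H$ acts cocompactly. So there are finitely many $H$-orbits of pairs of objects with intersecting supports. Also, the stabiliser of an object acts cocompactly on its support, which is convex, so it is quasiconvex. Given two objects $a,b$, the group $\mathrm{stab}(a)$ has finitely many orbits of objects adjacent to $a$. Hence $\{h \in H \mid hb \text{ adjacent to } a\}$ is a finite union of double cosets $\mathrm{stab}(a)\, h\, \mathrm{stab}(b)$, and it is separable by Theorem~\ref{thm:Separable}. The set $\{h \in H \mid hb=a\}$ and the set of the elements swapping the halfspaces of a given hyperplane are empty or cosets of quasiconvex subgroups, so they are separable too. So is the finite set $\mathrm{stab}(o) \backslash \{1\}$. Therefore, up to conjugacy, the claim asks $N$ to avoid finitely many separable sets, none of which contains $1$. Such a normal finite-index subgroup exists, proving Claim~\ref{claim:Subgroup}.

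\medskip \noindent
Set $\Phi:= \Omega/N$, two orbits being adjacent when they have adjacent representatives. This graph is finite, and it has no loops by (i) applied with $a=b$. Write $[a]$ for the orbit of an object $a$. Thanks to (ii), we can orient the hyperplanes in an $N$-invariant way. An oriented edge of $Y$ in a hyperplane $J$ is then labelled by $[J]$ or $[J]^{-1}$, according to its direction. The boundary of a square reads a commutator that is trivial in $A(\Phi)$. So the element $w(y,y') \in A(\Phi)$ read along a path from $y$ to $y'$ only depends on $y$ and $y'$, and we have $w(ny,ny')=w(y,y')$ for $n \in N$. For $\ell \in V(\Lambda)$, set
$$\varphi(\ell):= w(o,y) \, [\ell] \, w(o,y)^{-1} \quad \text{where } y \in C_\ell.$$
This does not depend on $y$, because $C_\ell$ is connected and the labels of its edges commute with $[\ell]$. If $\ell$ and $\ell'$ are adjacent, one can use the same $y$ for both, so $\varphi(\ell)$ and $\varphi(\ell')$ commute. Also, $w(o,no) \varphi(\ell) w(o,no)^{-1}= \varphi(n \ell)$ for $n \in N$. Thus, we get a morphism
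$$A(\Lambda) \rtimes N \to A(\Phi), \quad (r,n) \mapsto \varphi(r) \, w(o,no).$$
Let us prove that it is injective.

\medskip \noindent
A \emph{trip} is a finite sequence of steps starting from $o$. Each step either crosses an edge from the current vertex, or stays at the current vertex $y$ and reads $\ell^{\pm 1}$ for some $\ell$ with $y \in C_\ell$. The \emph{object} of the step is the hyperplane of the edge in the first case, and $\ell$ in the second case. Notice that the objects of two consecutive steps have intersecting supports. The \emph{content} of a trip is the product in $A(\Lambda)$ of the letters it reads. Its \emph{label} is the word obtained by recording the label of each edge crossed and $[\ell]^{\pm 1}$ for each letter $\ell^{\pm 1}$ read. By induction on the number of steps, the label of a trip with content $r$ and endpoint $y$ represents $\varphi(r) w(o,y)$.

\medskip \noindent
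Let $(r,n)$ be in the kernel, and fix a shortest trip with content $r$ and endpoint $no$. Assume that it is non-empty. Its label is trivial in $A(\Phi)$, so it contains a subword $[a]^\epsilon w [a]^{-\epsilon}$ such that all the letters of $w$ are adjacent to $[a]$. If $w$ is non-empty, then (i) shows that the step labelled by $[a]^\epsilon$ and the next step have adjacent objects. These two steps can be exchanged without modifying their objects, the content, or the endpoint. Indeed, two edges span a square by (M5); an edge next to a step reading $\ell^{\pm 1}$ lies in $C_\ell$, again by (M5); and two adjacent vertices of $\Lambda$ commute. After finitely many exchanges, $w$ is empty. By (i), the two steps labelled by $[a]^{\epsilon}$ and $[a]^{-\epsilon}$ now have the same object. So they cross an edge back and forth, or they read $\ell^{\epsilon} \ell^{-\epsilon}$. Deleting them shortens the trip, a contradiction. Hence $r=1$ and $no=o$, and (iii) yields $n=1$.
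\end{proof}

\section{A hyperbolic quotient}\label{section:Quotient}

\noindent
From now on, $\Gamma$ is a finite labelled graph all of whose labels are $\geq 6$. We assume that it has at least one edge, since otherwise $A(\Gamma)$ is free.

\subsection{Symmetrisation}

\noindent
Let $Q$ be the elementary abelian $2$-group with basis $V(\Gamma)$, written multiplicatively. Set $I:= \{ st \mid \{s,t\} \text{ edge of } \Gamma\} \subset Q$. Distinct edges give distinct elements of $I$, so we can define $m(st):=m_{st}$. Let $\Gamma^+$ be the graph with vertex-set $Q$ in which $p$ and $pq$ are connected by an edge labelled by $m(q)$, for all $p \in Q$ and $q \in I$. The group $Q$ acts on $\Gamma^+$ by translations, preserving the labels. Set $G:= A(\Gamma^+) \rtimes Q$.

\begin{lemma}\label{lem:Symmetrisation}
The group $A(\Gamma)$ embeds into $G$, and $G$ admits the relative presentation
$$\left\langle Q, \sigma \mid (\sigma q)^{m(q)} = (q \sigma)^{m(q)} \ (q \in I) \right\rangle.$$
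For every $q \in I$, the element $z_q:= (\sigma q)^{m(q)}$ is central in $G_q:= \langle \sigma, q \rangle \leq G$.
\end{lemma}

\begin{proof}
The basis $V(\Gamma) \subset Q$ induces a copy of $\Gamma$ in $\Gamma^+$, with the same labels. So $A(\Gamma)$ embeds into $A(\Gamma^+)$ by van der Lek's theorem on induced subgraphs \cite{vdL}.

\medskip \noindent
Let $\sigma$ be the Artin generator indexed by $1 \in Q$. The generator indexed by $p$ is $p \sigma p^{-1}$, and every braid relation is conjugate to the one between $\sigma$ and $q \sigma q$ for some $q \in I$. With $m=m(q)$, the two sides of this relation are $(\sigma q)^m q^m$ and $(q \sigma)^m q^m$. This gives the presentation. Finally, $z_q$ commutes with $\sigma q$, and $q z_q q = (q \sigma)^{m}=z_q$.
\end{proof}

\noindent
Let $K$ be the normal closure of $\{z_q \mid q \in I\}$ in $G$, and set
$$H:= G/K = \langle Q, \sigma \mid (\sigma q)^{m(q)} \ (q \in I) \rangle \quad \text{and} \quad W:= H/ \langle\!\langle \sigma^2 \rangle\!\rangle.$$
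We keep the notation $\sigma$, $q$, $Q$ in these quotients.

\subsection{Two polygonal complexes}

\paragraph{The complex $Z$.} For each $q \in I$, take a Euclidean triangle $[x,t,v_q]$ with angles $\pi/3$, $\pi/2$, $\pi/6$ at $x$, $t$, $v_q$ respectively, and glue these triangles along $[x,t]$. We define a simple complex of groups by placing $Q$ at $x$, the group $\langle \sigma \mid \sigma^2 \rangle$ at $t$ and on $[t,v_q]$, the dihedral group $D_q:= \langle \sigma,q \mid \sigma^2,q^2,(\sigma q)^{m(q)} \rangle$ at $v_q$, the group $\langle q \rangle$ on $[x,v_q]$, and trivial groups elsewhere. Its direct limit is $W$. In the local developments, the link of $x$ is the barycentric subdivision of $\Gamma^+$, the link of $t$ is the complete bipartite graph $K_{2,|I|}$, and the link of $v_q$ is a cycle of length $2m(q)$. Their girths are at least $6$, $4$, and $12$, so the complex of groups is non-positively curved. By \cite[Theorem~II.12.28]{BH}, the local groups embed into $W$ and the development $Z$ is CAT(0).

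\medskip \noindent
We merge the triangles around each translate of $v_q$ into a polygon. Then $Z$ is a locally finite polygonal complex whose vertices are the cosets $wQ$, whose edges are the cosets $w \langle \sigma \rangle$, and whose polygons are the cosets $wD_q$, $q \in I$. The polygon $wD_q$ has $m(q) \geq 6$ sides, namely the $w(\sigma q)^i \langle \sigma \rangle$, and its angles are $2\pi/3$. The link of a vertex is $\Gamma^+$. Every edge lies in a polygon. Edges and polygons are locally convex, hence embedded and convex. In particular, an edge whose endpoints lie in a polygon is a side of it.

\medskip \noindent
The next lemma records two familiar properties of $C(6)$ complexes.

\begin{lemma}\label{lem:Helly}
In $Z$, two distinct polygons that meet intersect in a single vertex or a single edge. Three pairwise intersecting polygons have a common vertex.
\end{lemma}

\begin{proof}
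The intersection of two distinct polygons is a convex subcomplex of their boundaries. It cannot contain two consecutive sides, because these make an angle $<\pi$. This proves the first assertion.

\medskip \noindent
Assume that $P_1,P_2,P_3$ pairwise intersect but have no common point. Choose points $a_1 \in P_2 \cap P_3$, $a_2 \in P_1 \cap P_3$, $a_3 \in P_1 \cap P_2$ that minimise the perimeter of the geodesic triangle they span. They are pairwise distinct. The two sides issued from $a_3$ lie in $P_1$ and $P_2$, and we claim that their angle is $\geq 2\pi/3$. If $P_1 \cap P_2$ is a vertex, then $P_1$ and $P_2$ define disjoint edges in the link of $a_3$, and the claim is clear. Otherwise, $P_1 \cap P_2$ is an edge $f$. Let $\alpha_1,\alpha_2$ be the angles the two sides make with a direction of $f$ at $a_3$. By minimality and the first variation formula, $\cos \alpha_1+ \cos \alpha_2 \leq 0$, so $\alpha_1+\alpha_2 \geq \pi$. In the link of $a_3$, a path between our two sides passes through a direction of $f$, and then has length $\geq \pi$, or it contains a whole edge of length $2\pi/3$. This proves the claim. The same holds at $a_1$ and $a_2$, which is impossible in a CAT(0) space. So $P_1 \cap P_2 \cap P_3$ is a non-empty subcomplex.
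\end{proof}

\paragraph{The complex $X$.} From the quotient $W$, we know that $Q$ embeds into $H$ and that $\sigma q$ has order $m(q)$ in $H$. Let $X$ be the polygonal complex whose vertices are the cosets $hQ$, which has an oriented edge $h$ from $hQ$ to $h\sigma Q$ for each $h \in H$, and which has a polygon with sides
$$h, \ h\sigma q, \ \ldots, \ h(\sigma q)^{m(q)-1}$$
for each $q \in I$ and each coset $h \langle \sigma q \rangle$. The quotient $H \to W$ induces an equivariant cellular map $\pi : X \to Z$, which restricts to an isomorphism on every closed cell. We say that a cell of $X$ lies \emph{over} its image. Subdividing each polygon of $X$ by the segments from its centre to the midpoints of its sides, we get a square complex. Let $Y$ denote its one-skeleton.

\begin{lemma}\label{lem:Hyperbolic}
The graph $Y$ is median and locally finite, $H$ acts on it properly and cocompactly, and $H$ is hyperbolic.
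\end{lemma}

\begin{proof}
The group $F:=Q \ast \langle \sigma \rangle$ acts on the tree with vertex-set $F/Q$ and edge-set $F$. The kernel of $F \to H$ acts freely on this tree, with quotient $X^{(1)}$. Since this kernel is normally generated by the $(\sigma q)^{m(q)}$, the complex $X$ is simply connected. Clearly, it is locally finite and $H$ acts on it properly and cocompactly.

\medskip \noindent
At the vertex $Q$, the outgoing edges are the $p \in Q$ and the incoming edges are the $p \sigma^{-1}$. A corner of a polygon connects $p\sigma^{-1}$ to $pq$ for some $q \in I$, and each pair $(p,q)$ gives exactly one corner. So the link is a simplicial bipartite graph. In the square complex, the other links are copies of $K_{2,|I|}$ and cycles of length $\geq 6$. Hence the square complex is CAT(0). Finally, cut a regular right-angled hyperbolic pentagon into five isometric quadrilaterals, and identify each square with such a quadrilateral, the angle $2\pi/5$ being at the centre of the polygon. All the links have girth $\geq 2\pi$, so this metric is CAT($-1$).
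\end{proof}

\subsection{Blocks}

\begin{definition}
A \emph{block} is a connected component of $\pi^{-1}(P)$ for some polygon $P$ of $Z$. We identify a block with the subgraph of $Y$ it contains.
\end{definition}

\noindent
For instance, the polygons $\langle \sigma q \rangle$ and $q \langle \sigma q \rangle$ of $X$ both lie over $D_q$ and they share the vertex $Q$, so they belong to the same block. Every polygon of $X$ lies in a block.

\begin{lemma}\label{lem:BlockConvex}
Blocks are convex in $Y$.
\end{lemma}

\begin{proof}
Let $B$ be a block over $P$, and assume that it contains two consecutive edges of a square, the latter lying in a polygon $\Pi$. If one of these edges contains the centre of $\Pi$, then $\Pi$ lies over $P$. Otherwise, $\pi(\Pi)$ shares two sides with $P$, so again $\pi(\Pi)=P$ by Lemma~\ref{lem:Helly}. In both cases $\Pi \subset B$, and (M1) applies.
\end{proof}

\noindent
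By definition, the $z_q$ generate $K$ as a normal subgroup. We now show that a single conjugate for each block suffices to generate it. We denote by $\bar{g}$ the image in $H$ of $g \in G$.

\begin{prop}\label{prop:Generation}
The group $K$ is generated by a family $(k_B)$ indexed by the blocks, such that, for each block $B$, we have $k_B=g z_q g^{-1}$ for some $g \in G$ and $q \in I$ with $\bar{g} \langle \sigma q \rangle$ a polygon of $B$.
\end{prop}

\begin{proof}
Let $\widehat{X}$ be the connected graph with vertex-set $G/Q$ that has an edge $g$ from $gQ$ to $g \sigma Q$ for each $g \in G$. The group $K$ acts freely on it with quotient $X^{(1)}$. Taking $o:=Q$ as a basepoint, we get an epimorphism $\pi_1(X^{(1)},o) \to K$. Fix a retraction $Y \to X^{(1)}$ that sends the part of $Y$ inside each polygon to the boundary of this polygon. By composition, we get an epimorphism $\theta : \pi_1(Y,o) \to K$.

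\medskip \noindent
Let $B$ be a block over a coset of $D_q$. At a vertex $\bar{g}Q$ such that the edge $\bar{g}$ lies in $B$, the edges of $X$ contained in $B$ are $\bar{g}$, $\bar{g} \sigma^{-1}$, $\bar{g}q$, and $\bar{g}q\sigma^{-1}$. Therefore, each component of the preimage of $B \cap X^{(1)}$ in $\widehat{X}$ has a coset $gG_q$ as its set of edges. In such a component, a lift of the oriented boundary of a polygon of $B$ goes from $gbQ$ to $gbz_qQ$ for some $b \in G_q$. Since $z_q$ is central in $G_q$, we have
$$gbz_qQ= (gz_qg^{-1}) \, gbQ.$$
Thus, all the polygons of $B$ define the same deck transformation $gz_qg^{-1}$ of this component.

\medskip \noindent
Now, fix a geodesic $\gamma_B$ in $Y$ from $o$ to its gate in $B$. The lift of its retraction ends in one of the components above, say $gG_q$, and we set $k_B:=gz_qg^{-1}$. The boundary of a square retracts to a power of the boundary of its polygon. So the previous paragraph shows that, for every square $S \subset B$ and every path $\delta \subset B$ from the endpoint of $\gamma_B$ to $S$,
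\begin{equation}\label{eq:Lasso}
\theta \left( \gamma_B \, \delta \, \partial S \, \delta^{-1} \gamma_B^{-1} \right) \in \langle k_B \rangle.
\end{equation}

\noindent
Let $K_0$ be the subgroup generated by all the $k_B$. We prove, by induction on $d(o,y)$, that $\theta(\gamma_1 \gamma_2^{-1}) \in K_0$ for all geodesics $\gamma_1,\gamma_2$ from $o$ to a vertex $y \in Y$. If they have the same last edge, this follows from the induction hypothesis. Otherwise, by (M4), their last edges $[y_1,y]$ and $[y_2,y]$ span a square $S$ whose fourth vertex $y_0$ satisfies $d(o,y_0)=d(o,y)-2$. Let $B$ be a block containing $S$. By Lemma~\ref{lem:BlockConvex} and (M2), there is a geodesic $\gamma_B \delta$ from $o$ to $y_0$ with $\delta \subset B$. The induction hypothesis, applied at $y_1$ and $y_2$, allows us to replace $\gamma_i$ with $\gamma_B \, \delta \, [y_0,y_i] \, [y_i,y]$. Then (\ref{eq:Lasso}) concludes the induction. Because $Y$ is bipartite, the loops $\gamma_1 \gamma_2^{-1}$ generate $\pi_1(Y,o)$. Hence $K_0=K$.
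\end{proof}

\section{Walls}\label{section:Walls}

\noindent
This section constructs the graph $\Lambda$ to which Proposition~\ref{prop:Wreath} will be applied, and it proves the two geometric properties on which the injectivity of $\psi$ relies, namely Propositions~\ref{prop:TwoSides} and~\ref{prop:Outer}.

\subsection{Construction}

\noindent
Every vertex $u \in Y$ is the barycentre of a cell of $X$, and we denote by $c(u)$ the set of the vertices of this cell. If $u$ and $u'$ are adjacent in $Y$, then one of $c(u)$ and $c(u')$ contains the other. Given a set $V$ of vertices of $Z$ and a block $B$, we consider the following induced subgraphs of $Y$:
$$N(V):= \{ u \mid \pi(c(u)) \cap V \neq \emptyset\} \quad \text{and} \quad N(B):= \{u \mid c(u) \cap B \neq \emptyset\}.$$
For a polygon $P$ of $Z$, let $V_P$ be its set of vertices. For an edge $e$ of $Z$, let $V_e$ be the union of the $V_P$ over all the polygons $P$ containing $e$.

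\begin{lemma}\label{lem:Ve}
Let $e$ be an edge of $Z$ and $P'$ a polygon that does not contain $e$.
\begin{itemize}
	\item[(i)] If $P'$ is disjoint from $e$, then it meets at most one polygon containing $e$.
	\item[(ii)] If $P'$ contains an endpoint $a$ of $e$, then $V_e \cap P'$ consists of $a$ and possibly of some of its two neighbours in $P'$.
\end{itemize}
In particular, $V_e \cap P'$ consists of at most three consecutive vertices of $P'$.
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:Helly}. Two distinct polygons containing $e$ intersect exactly along $e$, so a polygon that meets both of them meets $e$. This proves (i). In (ii), every polygon containing $e$ intersects $P'$ in $a$ or in an edge containing $a$.
\end{proof}

\begin{lemma}\label{lem:Convex}
For every edge $e$ of $Z$, the components of $N(V_e)$ are convex. For every block $B$ over a polygon $P$, the following assertions hold:
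\begin{itemize}
	\item if $u \in N(B)$, then every vertex of $c(u)$ that lies over $P$ belongs to $B$;
	\item $N(B)$ is a component of $N(V_P)$, and it is convex.
\end{itemize}
\end{lemma}

\begin{proof}
Let $V$ be $V_e$ or $V_P$. By Lemmas~\ref{lem:Helly} and~\ref{lem:Ve}, a polygon of $Z$ has either all its vertices or at most three consecutive vertices in $V$. As it has at least six vertices, a vertex of a polygon belongs to $V$ as soon as its two neighbours in this polygon do. Now, consider a square of $Y$ with three vertices in $N(V)$. Exactly one of its four vertices, say $x$, is a vertex of $X$. If $x \notin N(V)$, then the two midpoints in our square belong to $N(V)$, so the two neighbours of $x$ in the polygon lie over $V$ while $x$ does not. We have just excluded this. So $x \in N(V)$, and the whole square lies in $N(V)$. By (M1), the components of $N(V)$ are convex.

\medskip \noindent
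For any $u \in Y$, the vertices of $c(u)$ lying over $P$ are the vertices of a single cell over a cell of $P$, so they lie in a single block over $P$. This proves the first item. It follows that a vertex of $N(V_P)$ adjacent to $N(B)$ belongs to $N(B)$. Since $N(B)$ is connected, this proves the second item.
\end{proof}

\begin{definition}
A \emph{wall} is a pair $\ell=(e,C)$, where $e$ is an edge of $Z$ and $C$ is a component of $N(V_e)$. We say that $\ell$ lies \emph{over} $e$, and we write $C_\ell:=C$. The wall \emph{passes through} a block $B$ if $e$ is a side of $\pi(B)$ and $B \subset C$. We denote by $\Lambda$ the graph whose vertices are the walls, and in which two distinct walls are adjacent when they pass through a common block.
\end{definition}

\noindent
Given a block $B$ and a side $e$ of $\pi(B)$, exactly one wall $\ell$ over $e$ passes through $B$, and $N(B) \subset C_\ell$. We denote by $\Lambda(B)$ the set of the walls passing through $B$. It spans a finite complete subgraph of $\Lambda$.

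\medskip \noindent
The group $H$ acts on $\Lambda$, and the family $(C_\ell)$ is equivariant. Adjacent walls have intersecting $C_\ell$. A vertex of $Y$ belongs to $N(V_e)$ for only finitely many $e$, hence to $C_\ell$ for only finitely many $\ell$. So Lemmas~\ref{lem:Hyperbolic} and~\ref{lem:Convex} show that Proposition~\ref{prop:Wreath} applies:

\begin{cor}\label{cor:Target}
The group $A(\Lambda) \rtimes H$ virtually embeds into a finitely generated right-angled Artin group. \qed
\end{cor}

\subsection{Walls seen from a block}

\noindent
Given a block $B$ over $P$, the \emph{trace} of a vertex $u \in N(B)$ is $\pi(c(u)) \cap V_P$. It is a single vertex, the two endpoints of a side, or all of $V_P$. Our next lemma says that a wall over $e$ can only leave $N(B)$ near $e$.

\begin{lemma}\label{lem:Local}
Let $\ell=(e,C)$ be a wall passing through a block $B$, and let $u \in N(B)$ be a vertex whose trace is disjoint from $e$. Then:
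\begin{itemize}
	\item[(i)] every neighbour of $u$ in $C$ belongs to $N(B)$;
	\item[(ii)] if $\ell$ passes through a block $B' \neq B$, then $u \notin N(B')$.
\end{itemize}
\end{lemma}

\begin{proof}
Set $P:= \pi(B)$. We first prove that
\begin{equation}\label{eq:Trace}
\pi(c(u)) \cap V_e \subset V_P.
\end{equation}
This is clear if $u$ is a vertex of $X$. If $u$ is the centre of a polygon over $P'$, then $P'$ meets $P$ and is disjoint from $e$, so (\ref{eq:Trace}) follows from Lemma~\ref{lem:Ve}(i). Finally, assume that $u$ is the midpoint of an edge over $[a,b]$, where $a \in P \backslash e$. If (\ref{eq:Trace}) fails, then $b \notin P$ but $b \in P_1$ for some polygon $P_1$ containing $e$. Let $P'$ be a polygon containing $[a,b]$. As $P \cap P_1=e$, the polygons $P$, $P_1$, $P'$ are pairwise distinct. They pairwise intersect, so they have a common vertex $v \in e$, which is distinct from $a$ and $b$. By Lemma~\ref{lem:Helly}, $P' \cap P$ is an edge $[a,v]$ and $P' \cap P_1$ is an edge $[b,v]$. So $P'$ is a triangle, a contradiction.

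\medskip \noindent
From (\ref{eq:Trace}) and Lemma~\ref{lem:Convex}, we deduce that every vertex of $c(u)$ lying over $V_e$ belongs to $B$ and lies over $P \backslash e$. Let $u' \in C$ be a neighbour of $u$. If $c(u') \supset c(u)$, then $u' \in N(B)$. Otherwise, $c(u') \subset c(u)$ contains a vertex over $V_e$, so again $u' \in N(B)$. This proves (i). Next, assume that $\ell$ passes through $B'$ and that $u \in N(B')$. A vertex of $c(u) \cap B'$ lies over $V_e$, so it belongs to $B$ and lies over $P \backslash e$. Thus, $\pi(B')$ and $P$ share $e$ and another vertex, and they must coincide. Since $B$ and $B'$ intersect, $B=B'$. This proves (ii).
\end{proof}

\begin{prop}\label{prop:TwoSides}
Let $B$ be a block and let $\ell_1,\ell_2 \in \Lambda(B)$ lie over two disjoint sides of $\pi(B)$. Every wall adjacent to both $\ell_1$ and $\ell_2$ belongs to $\Lambda(B)$.
\end{prop}

\begin{proof}
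Set $P:=\pi(B)$ and $\ell_i=(e_i,C_i)$. Let $\ell=(f,C)$ be adjacent to both walls. For $i=1,2$, there is a polygon $P_i$ containing $e_i$ and $f$. If $f$ is not a side of $P$, then $P \cap P_i=e_i$, so $P$, $P_1$, $P_2$ pairwise intersect without having a common vertex. This contradicts Lemma~\ref{lem:Helly}. Hence $f \subset P$.

\medskip \noindent
By (M3), there is a vertex $y \in C \cap C_1 \cap C_2$. If $y \in N(B)$, then $N(B) \subset C$ because $N(B)$ is a connected subgraph of $N(V_f)$; so $\ell \in \Lambda(B)$, as desired. Assume for contradiction that $y \notin N(B)$. Let $u$ be the gate of $y$ in $N(B)$, and let $u'$ be the next vertex along a geodesic from $u$ to $y$. Then $u' \notin N(B)$, and $u' \in C_1 \cap C_2$ by convexity. By Lemma~\ref{lem:Local}(i), the trace of $u$ meets both $e_1$ and $e_2$. Moreover, $u' \notin N(B)$ implies that $c(u') \subset c(u)$ and that no vertex of $c(u')$ lies over $P$.

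\medskip \noindent
So $c(u)$ has at least three vertices, and $u$ is the centre of a polygon over some $P' \neq P$. The intersection $P \cap P'$ is a side $[a_1,a_2]$ with $a_i \in e_i$, and $u'$ is the midpoint of an edge over a side $f'$ of $P'$ disjoint from $[a_1,a_2]$. Let $b_i$ be the neighbour of $a_i$ in $P'$ that does not belong to $[a_1,a_2]$. As $u' \in C_i$, the side $f'$ meets $V_{e_i}$, so $b_i \in f'$ by Lemma~\ref{lem:Ve}(ii). Thus, $b_1$ and $b_2$ are equal or consecutive, and $P'$ has at most four sides. This is the desired contradiction.
\end{proof}

\noindent
Fix a vertex $o$ of $X$, and define the \emph{height} of a block $B$ as the distance in $Y$ from $o$ to $N(B)$.

\begin{prop}\label{prop:Outer}
For every block $B$, there exist two walls in $\Lambda(B)$, lying over two disjoint sides of $\pi(B)$, such that every other block through which one of them passes has greater height than $B$.
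\end{prop}

\begin{proof}
Let $u$ be the gate of $o$ in $N(B)$. It is not the centre of a polygon of $B$, since such a centre is distinct from $o$ and has all its neighbours in $N(B)$. So we can index the sides of $\pi(B)$ cyclically as $(e_i)_{i \in \mathbb{Z}/m\mathbb{Z}}$ in such a way that the trace of $u$ is contained in $e_0$. Because $m \geq 6$, the sides $e_0$, $e_2$, $e_{-2}$ are pairwise disjoint.

\medskip \noindent
Let $\ell \in \Lambda(B)$ be the wall over $e_2$ or $e_{-2}$. By Lemma~\ref{lem:Local}(i), the neighbours of $u$ in $C_\ell$ belong to $N(B)$, so none of them is closer to $o$ than $u$. By (M2), $u$ is also the gate of $o$ in $C_\ell$. If $\ell$ passes through $B' \neq B$, then $N(B') \subset C_\ell \backslash \{u\}$ by Lemma~\ref{lem:Local}(ii). Hence $d(o,N(B'))>d(o,u)=d(o,N(B))$.
\end{proof}

\section{A freeness criterion}\label{section:Free}

\noindent
The following statement is purely algebraic. Its point is that it requires no information about the conjugators, which we do not control.

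\begin{prop}\label{prop:Free}
Let $\Lambda$ be a simplicial graph and $\mathcal{B}$ a totally ordered set. For each $B \in \mathcal{B}$, let $\Lambda(B)$ be a finite set of pairwise adjacent vertices of $\Lambda$, and let $O(B) \subset \Lambda(B)$ be a subset of size two. Assume that:
\begin{itemize}
	\item[(a)] if $B'<B$, then $O(B) \cap \Lambda(B') = \emptyset$;
	\item[(b)] every vertex adjacent to both elements of $O(B)$ belongs to $\Lambda(B)$.
\end{itemize}
For each $B$, let $g_B \in A(\Lambda)$ be an arbitrary conjugate of $\prod_{\ell \in \Lambda(B)} \ell$. Then $(g_B)_{B \in \mathcal{B}}$ is a basis of a free subgroup.
\end{prop}

\begin{proof}
In the monoid ring $\mathbb{Z}[M(\Lambda)]$, set $\zeta_B:= \sum_{\ell \in \Lambda(B)} \ell$.

\begin{claim}\label{claim:Independent}
For every $n \geq 1$, the products $\zeta_{B_1} \cdots \zeta_{B_n}$, where $(B_1, \ldots, B_n) \in \mathcal{B}^n$, are linearly independent.
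\end{claim}

\noindent
Consider a non-trivial linear combination $f$ of these products. Let $\mathcal{S} \subset \mathcal{B}^n$ be the finite set of the tuples with non-zero coefficients, and let $(B_1, \ldots, B_n)$ be its largest element in the lexicographic order. We choose $x_j \in O(B_j)$ for $j=1, \ldots, n$ successively. If there is no $i<j$ with $B_i \geq B_j$, the choice is arbitrary. Otherwise, let $i$ be the largest such index.
\begin{itemize}
	\item If $B_i=B_j$, set $x_j:=x_i$.
	\item If $B_i>B_j$, then $x_i \notin \Lambda(B_j)$ by (a). By (b), we can choose $x_j \in O(B_j)$ not adjacent to $x_i$.
\end{itemize}
In both cases, $x_j$ is not adjacent to $x_i$. Consequently:
\begin{equation}\label{eq:Blocked}
\text{if $k<j$ and $x_j$ is adjacent to each of $x_k, \ldots, x_{j-1}$, then $B_k<B_j$.}
\end{equation}

\noindent
Let us compute the coefficient of $x_1 \cdots x_n$ in $f$. Assume that $y_1 \cdots y_n= x_1 \cdots x_n$ in $M(\Lambda)$, where $y_k \in \Lambda(B_k')$ for some tuple $(B_1', \ldots, B_n') \in \mathcal{S}$. We show by induction on $k$ that $y_k=x_k$ and $B_k'=B_k$. If this holds for the indices $<k$, then $B_k' \leq B_k$ by maximality, and $y_k \cdots y_n=x_k \cdots x_n$ by cancellation. As recalled in Section~\ref{section:Traces}, $y_k=x_j$ for some $j \geq k$ such that $x_j$ is adjacent to each of $x_k, \ldots, x_{j-1}$. Since $y_k \in O(B_j) \cap \Lambda(B_k')$, we get $B_j \leq B_k' \leq B_k$ from (a). By (\ref{eq:Blocked}), this forces $j=k$. So $y_k=x_k$ and $B_k'=B_k$, as desired. Therefore, the coefficient of $x_1 \cdots x_n$ in $f$ is the coefficient of the tuple $(B_1, \ldots, B_n)$, which is non-zero. This proves Claim~\ref{claim:Independent}.

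\medskip \noindent
Complete $\mathbb{Z}[M(\Lambda)]$ with respect to its grading by word length. The assignment $\ell \mapsto 1+ \ell$ defines a morphism $\mu$ from $A(\Lambda)$ to the units of the completion. Whatever the conjugator is,
$$\mu(g_B)= 1+ \zeta_B + (\text{terms of degree} \geq 2).$$
Let $w$ be a non-trivial element of the free group on $\mathcal{B}$. By Magnus' theorem \cite[Section~5.5]{MKS}, its expansion under $B \mapsto 1+T_B$, where the $T_B$ are non-commuting variables, has the form $1+f(T_B)+ (\text{terms of degree}>n)$ for some non-zero homogeneous polynomial $f$ of degree $n \geq 1$. Substituting $\mu(g_B)-1$ for $T_B$, we see that the term of degree $n$ in $\mu(w(g_B))$ is $f(\zeta_B)$. It is non-zero by Claim~\ref{claim:Independent}, hence $w(g_B) \neq 1$.
\end{proof}

\section{Proof of the main theorem}\label{section:Proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}.]
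We keep the notation of Sections~\ref{section:Quotient} and~\ref{section:Walls}. By Lemma~\ref{lem:Symmetrisation} and Corollary~\ref{cor:Target}, it suffices to embed $G$ into $A(\Lambda) \rtimes H$.

\medskip \noindent
For an edge $h \in H$ of $X$, let $\ell(h)$ be the wall over $\pi(h)$ whose subgraph $C_{\ell(h)}$ contains this edge. Notice that $h \cdot \ell(h')=\ell(hh')$. If $\Pi$ is a polygon of a block $B$, then $\ell$ restricts to a bijection from the sides of $\Pi$ to $\Lambda(B)$. Set $\omega_B:= \prod_{\ell \in \Lambda(B)} \ell \in A(\Lambda)$; the order of the factors does not matter. Define $\psi$ on the generators of $G$ by
$$\psi(p):=(1,p) \ \text{ for } p \in Q, \qquad \psi(\sigma):= (\ell(1), \sigma).$$
Fix $q \in I$ and set $m:=m(q)$. Since $(\sigma q)^m=(q \sigma)^m=1$ in $H$, we have
$$\big(\psi(\sigma) \psi(q)\big)^m = \Big( \prod_{i=0}^{m-1} \ell \big( (\sigma q)^i \big), 1 \Big) \quad \text{and} \quad \big(\psi(q) \psi(\sigma)\big)^m = \Big( \prod_{i=0}^{m-1} \ell \big( q(\sigma q)^i \big), 1 \Big).$$
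The edges that appear here are the sides of the polygons $\langle \sigma q \rangle$ and $q \langle \sigma q \rangle$. These two polygons belong to the same block $B_q$, so both products equal $\omega_{B_q}$. By Lemma~\ref{lem:Symmetrisation}, $\psi$ extends to a morphism $G \to A(\Lambda) \rtimes H$, and $\psi(z_q)= \omega_{B_q}$.

\medskip \noindent
The second coordinate of $\psi$ is the quotient map $G \to H$, so $\ker \psi \leq K$. Let $(k_B)$ be the generating family of $K$ given by Proposition~\ref{prop:Generation}. Write $k_B=gz_qg^{-1}$ with $\bar{g}B_q=B$, and write $\psi(g)=(r, \bar{g})$. Then
$$\psi(k_B)= r \, \omega_{\bar{g} B_q} \, r^{-1} = r \, \omega_B \, r^{-1} \in A(\Lambda).$$
Endow the set of the blocks with a total order along which the height is non-decreasing, and let $O(B) \subset \Lambda(B)$ be the pair of walls given by Proposition~\ref{prop:Outer}. Condition (a) of Proposition~\ref{prop:Free} follows from Proposition~\ref{prop:Outer}, and condition (b) follows from Proposition~\ref{prop:TwoSides}. So the $\psi(k_B)$ form a basis of a free group. As the $k_B$ generate $K$, we conclude that $\psi$ is injective on $K$, hence on $G$.
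\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Main}.]
By the references given in the statement, finitely generated right-angled Artin groups are linear over $\mathbb{Z}$, residually torsion-free nilpotent, and virtually RFRS; and they act properly on the universal covers of their Salvetti complexes. These properties pass to subgroups, so they hold for a finite-index subgroup of $A(\Gamma)$. Inducing the representation yields an embedding of $A(\Gamma)$ into some $\mathrm{GL}_n(\mathbb{Z})$. Inducing the action yields a proper action of $A(\Gamma)$ on a product of finitely many copies of the cube complex. The remaining assertions are the cited consequences of these properties.
\end{proof}

\addcontentsline{toc}{section}{References}

{\footnotesize
\begin{thebibliography}{MKS76}

\bibitem[Ago08]{AgolFibering} I.~Agol. Criteria for virtual fibering. \emph{J. Topol.}, 1:269--284, 2008.

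\bibitem[Ago13]{Agol} I.~Agol. The virtual Haken conjecture (with an appendix by I.~Agol, D.~Groves, and J.~Manning). \emph{Doc. Math.}, 18:1045--1087, 2013.

\bibitem[BH99]{BH} M.~Bridson and A.~Haefliger. \emph{Metric spaces of non-positive curvature}. Springer, 1999.

\bibitem[Big01]{Bigelow} S.~Bigelow. Braid groups are linear. \emph{J. Amer. Math. Soc.}, 14:471--486, 2001.

\bibitem[Bru92]{Brunner} A.~Brunner. Geometric quotients of link groups. \emph{Topology Appl.}, 48:245--262, 1992.

\bibitem[Che00]{Chepoi} V.~Chepoi. Graphs of some CAT(0) complexes. \emph{Adv. in Appl. Math.}, 24:125--179, 2000.

\bibitem[CL63]{CL} D.~Cohen and R.~Lyndon. Free bases for normal subgroups of free groups. \emph{Trans. Amer. Math. Soc.}, 108:526--537, 1963.

\bibitem[CP01]{CP} J.~Crisp and L.~Paris. The solution to a conjecture of Tits on the subgroup generated by the squares of the generators of an Artin group. \emph{Invent. Math.}, 145:19--36, 2001.

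\bibitem[CW02]{CohenWales} A.~Cohen and D.~Wales. Linearity of Artin groups of finite type. \emph{Israel J. Math.}, 131:101--123, 2002.

\bibitem[Dig03]{Digne} F.~Digne. On the linearity of Artin braid groups. \emph{J. Algebra}, 268:39--57, 2003.

\bibitem[DK92]{DK} G.~Duchamp and D.~Krob. The lower central series of the free partially commutative group. \emph{Semigroup Forum}, 45:385--394, 1992.

\bibitem[Gen22]{Mediangle} A.~Genevois. Rotation groups, mediangle graphs, and periagroups: a unified point of view on Coxeter groups and graph products of groups. arXiv:2212.06421, 2022.

\bibitem[Gen23]{SpecialBis} A.~Genevois. Special cube complexes revisited: a quasi-median generalization. \emph{Canad. J. Math.}, 75:743--777, 2023.

\bibitem[Gen24]{Rotation} A.~Genevois. Rotation groups virtually embed into right-angled rotation groups. arXiv:2404.15652, 2024.

\bibitem[GH10]{GH} E.~Guentner and N.~Higson. Weak amenability of CAT(0)-cubical groups. \emph{Geom. Dedicata}, 148:137--156, 2010.

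\bibitem[Hae21]{HaettelCubulated} T.~Haettel. Virtually cocompactly cubulated Artin--Tits groups. \emph{Int. Math. Res. Not.}, 2021(4):2919--2961, 2021.

\bibitem[Hae22]{HaettelTriangle} T.~Haettel. Cubulation of some triangle-free Artin groups. \emph{Groups Geom. Dyn.}, 16:287--304, 2022.

\bibitem[HJP16]{HJP} J.~Huang, K.~Jankiewicz, and P.~Przytycki. Cocompactly cubulated 2-dimensional Artin groups. \emph{Comment. Math. Helv.}, 91:519--542, 2016.

\bibitem[Hru92]{Hrushovski} E.~Hrushovski. Extending partial isomorphisms of graphs. \emph{Combinatorica}, 12:411--416, 1992.

\bibitem[HsW99]{HsuWise} T.~Hsu and D.~Wise. On linear and residual properties of graph products. \emph{Michigan Math. J.}, 46:251--259, 1999.

\bibitem[HW08]{HWSpecial} F.~Haglund and D.~Wise. Special cube complexes. \emph{Geom. Funct. Anal.}, 17:1551--1620, 2008.

\bibitem[HW10]{HWCox} F.~Haglund and D.~Wise. Coxeter groups are virtually special. \emph{Adv. Math.}, 224:1890--1903, 2010.

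\bibitem[Jan22]{Jankiewicz} K.~Jankiewicz. Residual finiteness of certain 2-dimensional Artin groups. \emph{Adv. Math.}, 405:108487, 2022.

\bibitem[Kra02]{Krammer} D.~Krammer. Braid groups are linear. \emph{Ann. of Math.}, 155:131--156, 2002.

\bibitem[Min06]{Minasyan} A.~Minasyan. Separable subsets of GFERF negatively curved groups. \emph{J. Algebra}, 304:1090--1100, 2006.

\bibitem[MKS76]{MKS} W.~Magnus, A.~Karrass, and D.~Solitar. \emph{Combinatorial group theory}. Dover, 1976.

\bibitem[NR97]{NR} G.~Niblo and L.~Reeves. Groups acting on CAT(0) cube complexes. \emph{Geom. Topol.}, 1:1--7, 1997.

\bibitem[PW14]{PW} P.~Przytycki and D.~Wise. Graph manifolds with boundary are virtually special. \emph{J. Topol.}, 7:419--435, 2014.

\bibitem[Sag95]{Sageev} M.~Sageev. Ends of group pairs and non-positively curved cube complexes. \emph{Proc. London Math. Soc.}, 71:585--617, 1995.

\bibitem[Sco84]{Scott} E.~Scott. The embedding of certain linear and abelian groups in finitely presented simple groups. \emph{J. Algebra}, 90:323--332, 1984.

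\bibitem[Ser89]{Servatius} H.~Servatius. Automorphisms of graph groups. \emph{J. Algebra}, 126:34--60, 1989.

\bibitem[vdL83]{vdL} H.~van der Lek. \emph{The homotopy type of complex hyperplane complements}. PhD thesis, Nijmegen, 1983.

\bibitem[Wis14]{WiseICM} D.~Wise. The cubical route to understanding groups. In \emph{Proceedings of the International Congress of Mathematicians, Seoul 2014}, vol.~II, 1075--1099.

\end{thebibliography}
}

\end{document}
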